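# Bases in weak Hilbert spaces

Claude

*Autonomous unpublished manuscript*

## § 0. Notations

The subject of this paper is the approximation of the identity operator by the partial sums of a Schauder basis. In Reinov's paper [14], approximation problems are turned, by trace duality and absolutely summing operators, into problems about tensor elements. The counterexamples there come from elements which generate the zero operator and are nevertheless detected by a trace. In the weak Hilbert spaces of Pisier [12], [13], Fredholm theory excludes such elements, and all subspaces and quotients have the approximation property. Whether every separable weak Hilbert space has a basis is a question going back to the introduction of the class (see [13] and the survey [2]).

We prove the following three results.

* **Every separable weak Hilbert space has a Schauder basis.** The basis constant is controlled by the weak Hilbert constant alone, also in finite dimensions (Theorem 2.2).
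* A space is weak Hilbert if and only if there are uniformly bounded projections $P_n$ of rank $O(n)$ such that the $n$-dimensional subspaces of $\ker P_n$ are uniformly Euclidean (Theorem 2.4).
* In a weak Hilbert space, the Euclidean distance of $n$-dimensional subspaces is $O((\log\log n)^\beta)$ for some $\beta<1$. No single $\beta<1$ serves for all such spaces (Corollary 2.3 and Theorem 3.1).

The closest earlier results that I know are these. Bases were found in the subspaces of quotients of the 2-convexified Tsirelson space by Johnson [5], and in those of separable weak Hilbert lattices by Nielsen and Tomczak-Jaegermann [11]. In the general case, Maurey and Pisier obtained a finite dimensional decomposition (see [10]), which by itself does not give a basis (Szarek [15]). The general estimate of the Euclidean distance was $O(\log n)$ [12]. For weak Hilbert spaces with an unconditional basis, the distance grows more slowly than every iterated logarithm [11].

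All spaces are real. We write $|\cdot|$ for Euclidean norms and for cardinalities, $\varepsilon_i$ for independent random signs, and $g_i$ for independent standard Gaussian variables. A finite dimensional space $E$ is *$K$-Euclidean* if $d(E):=d(E,\ell_2^{\dim E})\le K$. Put
$$d_n(X)=\sup\{d(E):\ E\subset X,\ \dim E\le n\}.$$

Of the equivalent definitions in [12], [13] we use the following one. A Banach space $X$ is *weak Hilbert* if
$$w(X):=\sup\big\{|\det(f_i(x_j))_{i,j\le n}|^{1/n}:\ n\ge1,\ x_j\in B_X,\ f_i\in B_{X^*}\big\}<\infty .$$

A *Gaussian vector* in $X$ is a vector $G=ug$, where $u:\ell_2^N\to X$ is an operator and $g=(g_i)_{i\le N}$. Its strong and weak moments are
$$\ell(G)=(\mathbb E\|G\|^2)^{1/2},\qquad \sigma(G)=\sup_{f\in B_{X^*}}(\mathbb E f(G)^2)^{1/2}=\|u\|.$$

We shall use five known properties of a weak Hilbert space $X$. The first four are in [12] and [13, Chapters 10–14], and the fifth is the theorem of Johnson and Pisier [6]. Here and in §§ 1, 2, the letter $C$ denotes constants which depend only on an upper bound for $w(X)$ and may change from line to line.

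**(W1)** $X$ is reflexive. Its dual, subspaces and quotients have weak Hilbert constant at most $w(X)$.

**(W2)** Every $n$-dimensional subspace contains a subspace of dimension at least $n/C$ which is $C$-Euclidean and $C$-complemented in $X$. Also, $d_n(X)\le Cn^{1/4}$.

**(W3)** (Weak cotype 2.) For $u:\ell_2^N\to X$ and $r\ge1$ there is an orthogonal projection $P$ of rank less than $r$ with $\|u(1-P)\|\le Cr^{-1/2}\ell(ug)$.

**(W4)** ($K$-convexity.) The Rademacher and Gaussian projections in $L_2(X)$ have norm at most $C$. In particular, for $u:\ell_2^N\to X$ there is $v:\ell_2^N\to X^*$ with $\ell(vg)\le C$ and $\mathbb E\langle vg,ug\rangle=\ell(ug)$.

**(W5)** For every $n$-dimensional $F\subset X$ there is an operator $T$ on $X$ with $T|_F=\mathrm{id}$, $\|T\|\le C$ and $\operatorname{rank}T\le Cn$.

Finally, a space $Z$ has the *property $H(n,K)$* if
$$K^{-2}\sum\|x_i\|^2\le\mathbb E\Big\|\sum\varepsilon_ix_i\Big\|^2\le K^2\sum\|x_i\|^2\qquad(x_1,\dots,x_n\in Z).\tag{1}$$
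This holds if $d_n(Z)\le K$. By grouping the vectors, $H(n,K)$ implies $H(n^2,K^2)$. By applying (1) to the vectors $g_ix_i$, it also implies (1) with $g_i$ in place of $\varepsilon_i$. The Gaussian form of (1) gives
$$d_n(Z)\le cK^2\tag{2}$$
with an absolute constant $c$. This is Kwapień's theorem, combined with Tomczak-Jaegermann's theorem on computing type 2 and cotype 2 constants with $n$ vectors (see [16]).

## § 1. Euclidean structure in subspaces of small codimension

Johnson proved that, for each $n$, a weak Hilbert space has a subspace $Z$ of finite codimension with $d_n(Z)\le C$ (see [13, Chapter 14]). The aim of this section is to show that codimension $n$ is enough. As in his argument, we combine many systems of vectors which violate (1). In place of unconditionality we use the smallness of a weak moment, which can be obtained at a polynomial cost.

Throughout the section, $X$ is weak Hilbert and $w=w(X)$.

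**1.1. Lemma.** *Let $x_1,\dots,x_r\in X$, $f_1,\dots,f_r\in B_{X^*}$ and $M=(f_i(x_j))$. Then*
$$\mathbb E\Big\|\sum\varepsilon_jx_j\Big\|^2\ge\frac r{ew^2}\,|\det M|^{2/r}.$$

*Proof.* Put $y_k=\sum_j\varepsilon_{jk}x_j$ for $k\le r$. By the definition of $w$,
$$(\det M)^2\det(\varepsilon_{jk})^2\le w^{2r}\prod_k\|y_k\|^2 .$$
Take expectations, and use the independence of the $y_k$ and $\mathbb E\det(\varepsilon_{jk})^2=r!\ge(r/e)^r$. $\blacksquare$

**1.2. Proposition.** *Let $m,h$ be positive integers. Let $\Gamma$ be the sum of at most $m^h$ independent Gaussian vectors $G_a$ in $X$, and put $s=(\sum\ell(G_a)^2)^{1/2}$. Then*
$$s\le C_h\big(\ell(\Gamma)+m\sigma(\Gamma)\big),\qquad \ell(\Gamma)\le C_h\big(s+m\sigma(\Gamma)\big),$$
*where $C_h$ depends only on $h$ and $w$.*

*Proof.* Write $\sigma=\sigma(\Gamma)$. Let $s_A$ be the supremum of $(\sum_{a\le A}\ell(G'_a)^2)^{1/2}$ over all systems of $A$ Gaussian vectors such that
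$$\sum_a\mathbb Ef(G'_a)^2\le\mathbb Ef(\Gamma)^2\qquad(f\in X^*).\tag{3}$$
If $A=1$, then (3) means that $\Gamma$ has the law of $G_1'$ plus an independent Gaussian vector. Hence $s_1=\ell(\Gamma)$. The first inequality of the proposition therefore follows by $h$ applications of the estimate
$$s_{mB}\le C(s_B+m\sigma)\qquad(B\ge1),\tag{4}$$
which we now prove.

Let $A=mB$. Take a non-zero system $(G'_a)_{a\le A}$ satisfying (3), and define $t$ by $\sum\ell(G_a')^2=2At^2$. We first equalize the moments by the usual splitting. Replace each non-zero $G'_a$ by $\lfloor\ell(G'_a)^2/t^2\rfloor$ copies of $tG'_a/\ell(G'_a)$. This gives at least $A$ vectors. Keep $A$ of them, realize them independently, and call them $\xi_1,\dots,\xi_A$. They satisfy (3), and $\ell(\xi_i)=t$. By the equivalence of Gaussian moments and the Paley–Zygmund inequality, $\mathbb P(\|\xi_i\|\ge t/2)\ge\rho$ for an absolute constant $\rho>0$.

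We may work in a finite dimensional subspace containing all these vectors. Choose a functional $F_j$ of norm at most 1, depending measurably on $\xi_j$ alone, with $F_j(\xi_j)=\|\xi_j\|$. Independence and (3) give
$$\sum_j\sum_{i\ne j}\mathbb EF_j(\xi_i)^2\le A\sigma^2 .$$
Partition the indices at random into $B$ groups $I$ of size $m$. Two given indices fall into the same group with probability at most $1/B$. So we can fix a partition for which
$$\sum_I\mathbb E\Delta_I\le m\sigma^2,\qquad\text{where }\ \Delta_I=\sum_{i,j\in I,\ i\ne j}F_j(\xi_i)^2 .$$

Put $J_I=\{i\in I:\|\xi_i\|\ge t/2\}$. For all values of the $\xi_i$ we have
$$16ew^2\,\mathbb E_\varepsilon\Big\|\sum_{i\in I}\varepsilon_i\xi_i\Big\|^2\ge t^2|J_I|-16m\Delta_I .\tag{5}$$
Indeed, if $\Delta_I>t^2/16$, the right side is negative. Otherwise, the matrix $(F_j(\xi_i))_{i,j\in J_I}$ has diagonal entries at least $t/2$, and its off-diagonal part has norm at most $t/4$. All its singular values are then at least $t/4$. Now (5) follows from Lemma 1.1, since deleting the terms outside $J_I$ does not increase the left side.

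The $B$ Gaussian vectors $\sum_{i\in I}\xi_i$ satisfy (3), and inserting signs does not change their laws. Integrating (5) and summing over $I$, we get
$$16ew^2s_B^2\ge\rho At^2-16m^2\sigma^2 .$$
This proves (4).

The second inequality follows by duality. Write $\Gamma=ug$ and $G_a=uP_ag$, where the $P_a$ are coordinate projections with sum $1$. Choose $v$ by (W4). By (W3) for $X^*$, there is an orthogonal projection $P$ of rank less than $m^2$ such that $v'=v(1-P)$ has norm at most $C/m$. Also $\ell(v'g)\le\ell(vg)\le C$. The first inequality, applied in $X^*$, gives $\sum_a\ell(v'P_ag)^2\le C_h^2$. Consequently,
$$\ell(\Gamma)=\mathbb E\langle vPg,uPg\rangle+\sum_a\mathbb E\langle v'P_ag,G_a\rangle\le C\ell(uPg)+C_hs\le Cm\sigma+C_hs.\qquad\blacksquare$$

To find sums with a small weak moment, we need an estimate for the canonical absolutely 2-summing operators on $X$. The ball $B_{X^*}$ carries the weak* topology.

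**1.3. Lemma.** *Let $\mu$ be a Radon probability measure on $B_{X^*}$ and let $j:X\to L_2(\mu)$ be the canonical operator. For every $n$ there is a subspace $Z$ of codimension less than $n$ with*
$$\|j|_Z\|\le\eta:=d_n(X)/\sqrt n .$$

*Proof.* Suppose not. Then we can choose successively unit vectors $x_1,\dots,x_n$ such that the $jx_i$ are mutually orthogonal and $\|jx_i\|>\eta$. Let $u$ map $\ell_2^n$ onto their span, with $\|u\|=1$ and $\|u^{-1}\|\le d_n(X)$. The vectors $h_i=jx_i/\|jx_i\|$ are orthonormal, and testing on $u^{-1}x_i$ shows that $|(ju)^*h_i|>n^{-1/2}$. Hence
$$1<\|ju\|_{HS}^2=\int|u^*f|^2\,d\mu(f)\le1,$$
a contradiction. $\blacksquare$

**1.4. Lemma.** *Let $\mathcal G$ be a family of Gaussian vectors with $\ell(G)\le1$. Suppose that every closed subspace of codimension less than $n$ contains the values of some member of $\mathcal G$. Then there are $G_1,\dots,G_n\in\mathcal G$, not necessarily distinct, such that*
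$$\sup_{f\in B_{X^*}}\sum_{a\le n}\mathbb Ef(G_a)^2\le10\,d_n(X)\sqrt n .$$

*Proof.* The functions $\varphi_G(f)=\mathbb E|f(G)|$ are continuous on $B_{X^*}$. By Lemma 1.3, for every $\mu$ there is $G\in\mathcal G$ with
$$\int\varphi_G\,d\mu\le\mathbb E\|jG\|\le\eta .$$
By the Hahn–Banach theorem in $C(B_{X^*})$, some finite convex combination of the $\varphi_G$ is at most $2\eta$ everywhere.

Draw $G_1,\dots,G_n$ independently, with the weights of this combination. Given these choices, draw independent vectors $\xi_a$ with the laws of the $G_a$. Jensen's inequality, symmetrization and the contraction theorem [8, Theorem 4.12] give
$$\mathbb E\sup_f\sum_a\varphi_{G_a}(f)\le\mathbb E\sup_f\sum_a|f(\xi_a)|\le2n\eta+4\,\mathbb E\Big\|\sum_a\varepsilon_a\xi_a\Big\|\le6\,d_n(X)\sqrt n .$$
Fix a choice of the $G_a$ for which the supremum on the left is at most its mean. It remains to note that $\mathbb Ef(G)^2=\frac\pi2\varphi_G(f)^2\le\frac\pi2\varphi_G(f)$. $\blacksquare$

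**1.5. Theorem.** *For every $n$ there is a closed subspace $Z_n\subset X$ of codimension less than $n$ with $d_{n^2}(Z_n)\le C$.*

*Proof.* Let $M>1$. Call a system $(x_i)_{i\le n^2}$ *bad* if one of the two numbers
$$\ell\Big(\sum g_ix_i\Big),\qquad\Big(\sum\|x_i\|^2\Big)^{1/2}$$
equals 1 and the other is less than $1/M$. Suppose that every closed subspace of codimension less than $n$ contains a bad system.

Apply Lemma 1.4 to the Gaussian sums of the bad systems. Of the $n$ systems obtained, keep $A\ge n/2$ for which the same one of the two numbers equals 1. Denote them by $(x_{ai})_i$, $a\le A$, and put $\Gamma=\sum_{a,i}g_{ai}x_{ai}$. By Lemma 1.4 and (W2), $\sigma(\Gamma)\le Cn^{3/8}$.

We can regard $\Gamma$ as the sum of the $A$ vectors $\sum_ig_{ai}x_{ai}$, or as the sum of the $An^2\le n^3$ vectors $g_{ai}x_{ai}$. For one of these decompositions the number $s$ of Proposition 1.2 equals $\sqrt A$. For the other it is less than $\sqrt A/M$. The two inequalities of that proposition, with $m=\lceil n^{1/16}\rceil$ and $h=48$, give
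$$\sqrt A\le C_0\big(\sqrt A/M+n^{7/16}\big),$$
where $C_0$ depends only on $w$.

For $M=2C_0$ this is impossible when $n\ge n_0(w)$. For such $n$, some subspace $Z_n$ of codimension less than $n$ contains no bad system, and (2) applies to it. For $n<n_0(w)$, take $Z_n=X$. $\blacksquare$

## § 2. Approximation by projections

We first turn the operators of (W5) into projections. The algebraic device used for this goes back to Johnson (see [3], and also Lusky [9]). It needs a complemented copy of the range of $T-T^2$, which is usually added to the space from outside. Theorem 1.5 allows us to make this range Euclidean, so that a copy can be found in $X$ itself.

**2.1. Proposition.** *Let $X$ be weak Hilbert, and let $F\subset X$ and $G\subset X^*$ be subspaces of dimension at most $n$. Then there is a projection $P$ on $X$ with*
$$P|_F=\mathrm{id},\qquad P^*|_G=\mathrm{id},\qquad\|P\|\le C,\qquad\operatorname{rank}P\le Cn .$$

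*Proof.* Enlarge $G$ by adding $Z_n^\perp$. By (W5) for $X$ and $X^*$, and by reflexivity, there are operators $T_1,T_2$ on $X$, of norm at most $C$ and rank at most $Cn$, such that $T_1$ fixes $F$ and $T_2^*$ fixes $G$. Define $T$ by
$$1-T=(1-T_2)(1-T_1).$$
Then $T$ fixes $F$, $T^*$ fixes $G$, $\|T\|\le C$ and $r:=\operatorname{rank}T\le Cn$.

The space $D=(T-T^2)X$ is $T$-invariant and lies in $TX\cap Z_n$. It is $C$-Euclidean: this follows from Theorem 1.5 if $r\le n^2$, and otherwise $n$ and $r$ are bounded by a constant.

By (W2), either $\dim X\le Cr$, in which case we take $P=1$, or there are operators $i_0:\ell_2^{3r}\to X$ and $j_0:X\to\ell_2^{3r}$ of norm at most $C$ with $j_0i_0=1$. The subspace $\ker(Ti_0)\cap(j_0TX)^\perp$ has dimension at least $r$. Choose in it a subspace $D'$ with $\dim D'=\dim D$. Restrict $i_0$ to $D'$, follow $j_0$ by the orthogonal projection onto $D'$, and identify $D'$ with $D$ by a $C$-isomorphism. We obtain operators $i:D\to X$ and $j:X\to D$ of norm at most $C$ with
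$$ji=1,\qquad Ti=0,\qquad jT=0 .$$

Let $e:D\to X$ be the inclusion and $S:D\to D$ the restriction of $T$. Let $B$ be $T-T^2$, regarded as an operator from $X$ to $D$. Put
$$P=T+ej+iB+i(1-S)j .$$
Since $je=0$ and $Bi=0$, we have
$$TP=T^2+eSj,\qquad jP=B+(1-S)j,\qquad BP=SB+(S-S^2)j .$$
Substituting these into $P^2=TP+e\,jP+i\,BP+i(1-S)\,jP$ gives $P^2=P$. Moreover, $\|P\|\le C$ and $\operatorname{rank}P\le2r$.

If $Tx=x$, then $jx=0$ and $Bx=0$, so $Px=x$. If $fT=f$, then $fe=0$ and $fi=0$, so $fP=f$. $\blacksquare$

**2.2. Theorem.** *Every separable weak Hilbert space $X$, of finite or infinite dimension, has a Schauder basis whose constant is bounded in terms of $w(X)$ alone. More precisely, $X$ has a Schauder decomposition, with constant at most $C$, into finite dimensional $C$-Euclidean subspaces.*

*Proof.* Let $(x_k)_{k\ge0}$ be dense in $X$. Let $R\ge2$ be an integer at least twice the constant of Proposition 2.1. Start with $P_0=0$. Given a projection $P_k$ of rank at most $R^k$, apply the proposition, with $n=2R^k$, to
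$$F=P_kX+\mathbb Rx_k,\qquad G=P_k^*X^*+Z_{R^k}^\perp .$$
We obtain a projection $P_{k+1}$ such that
$$\|P_{k+1}\|\le C,\quad\operatorname{rank}P_{k+1}\le R^{k+1},\quad P_{k+1}P_k=P_kP_{k+1}=P_k,\quad\ker P_{k+1}\subset Z_{R^k}.\tag{6}$$

The $P_k$ converge strongly to the identity. So the spaces $E_k=(P_{k+1}-P_k)X$, with the zero ones omitted, form a Schauder decomposition. For $k\ge3$ we have $E_k\subset Z_{R^{k-1}}$ and $\dim E_k\le R^{k+1}\le R^{2(k-1)}$. Thus $E_k$ is $C$-Euclidean by Theorem 1.5. The spaces $E_0,E_1,E_2$ have bounded dimension.

In each $E_k$ choose a basis which is $C$-equivalent to an orthonormal one, and write these bases one after another. Every partial sum operator has the form $P_k+Q(P_{k+1}-P_k)$, where $Q$ is a projection on $E_k$ of norm at most $C$. These operators are uniformly bounded and converge strongly to the identity. $\blacksquare$

By (W1), the theorem applies with one and the same constant to all separable subspaces of quotients of a weak Hilbert space. In general the basis cannot be chosen unconditional, by Komorowski's example [7].

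**2.3. Corollary.** *If $X$ is weak Hilbert, then $d_n(X)\le C\log\log n$ for $n\ge3$. Moreover, $d_n(X)=O((\log\log n)^\beta)$ for some $\beta=\beta(X)<1$.*

*Proof.* We may assume that $X$ is separable. Put $k_j=2^j+2$, so that $k_{j+1}=2(k_j-1)$. By (6), all subspaces of $\ker P_{k_j}$ of dimension at most $R^{k_{j+1}}$ are $C$-Euclidean.

Let $\dim E\le n$, and let $J\ge0$ be the least integer with $R^{k_{J+1}}\ge n$. Then $J+2\le C\log\log n$. Denote by $D_0,\dots,D_{J+1}$ the projections
$$P_{k_0},\quad P_{k_1}-P_{k_0},\quad\dots,\quad P_{k_J}-P_{k_{J-1}},\quad1-P_{k_J}.$$
Each $D_jE$ is $C$-Euclidean. Hence $\nu(x)=(\sum_j\|D_jx\|^2)^{1/2}$ is $C$-equivalent on $E$ to a Euclidean norm. The first assertion follows from
$$\|x\|\le\sqrt{J+2}\;\nu(x),\qquad\nu(x)\le C\sqrt{J+2}\;\|x\| .$$

Every space finitely representable in $X$ is weak Hilbert, so $X$ is superreflexive. By the Gurarii–James theorem [4], there are $1<p\le2\le q<\infty$ such that basic sequences in $X$ with constant at most $C$ satisfy uniform upper $\ell_p$- and lower $\ell_q$-estimates. Applying these to $(D_jx)_j$ gives $d(E)=O((J+2)^{1/p-1/q})$. $\blacksquare$

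**2.4. Theorem.** *For a Banach space $X$ the following are equivalent:*

1) *$X$ is weak Hilbert;*

2) *there is $K$ such that for every $n$ some projection $P$ on $X$ satisfies $\|P\|\le K$, $\operatorname{rank}P\le Kn$ and $d_n(\ker P)\le K$;*

3) *the same holds with the condition $d_n(\ker P)\le K$ replaced by the property $H(n,K)$ of $\ker P$.*

*The constants in these conditions are bounded in terms of one another.*

*Proof.* For 1) ⇒ 2), apply Proposition 2.1 with $G=Z_n^\perp$. The implication 2) ⇒ 3) was noted in § 0.

Assume 3). In the rest of this proof, $C$ depends on $K$. Let $M=(f_i(x_j))_{i,j\le n}$, where $x_j\in B_X$ and $f_i\in B_{X^*}$. Take the projection $P$ corresponding to $\lceil\sqrt n\,\rceil$. Its rank $r$ is at most $C\sqrt n$. Its kernel has $H(n,K^2)$, so $d_n(\ker P)\le C$ by (2).

The vectors $(1-P)x_j$ thus lie in a $C$-Euclidean space. Therefore $M_1=(f_i((1-P)x_j))$ is a product of two matrices of Hilbert–Schmidt norm at most $C\sqrt n$, and its singular values have sum at most $Cn$. Also $\operatorname{rank}(M-M_1)\le r$ and $\|M\|\le n$. If $r\le n/2$, it follows that
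$$|\det M|\le n^r\Big(\frac{Cn}{n-r}\Big)^{n-r}\le C^n .$$
If $r>n/2$, then $n\le C$ and Hadamard's inequality suffices. $\blacksquare$

## § 3. Counterexamples

Theorem 2.4 gives a way to construct weak Hilbert spaces. We use it to show that the exponent in Corollary 2.3 cannot be kept away from 1.

**3.1. Theorem.** *For every $\beta<1$ there is a separable weak Hilbert space $X$ such that $d_n(X)\ge(\log\log n)^\beta$ for infinitely many $n$.*

Fix $\alpha\in(0,1/2)$ with $2\alpha>\beta$. In this section $C$ depends only on $\alpha$, and $L$ is a sufficiently large integer. We shall join $L$ Euclidean blocks by means of the matrix of fractional integration. Its columns form a conditional basis of the kind found by Babenko [1].

Define $a_k$ by $\sum_{k\ge0}a_kz^k=(1-z)^{-\alpha}$, put $a_k=0$ for $k<0$, and let $V=(a_{j-l})_{l,j\le L}$. For $k\ge0$ we have $0<a_k\le1$ and $a_k\asymp(k+1)^{\alpha-1}$. Hence
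$$\sum a_k^2\le C,\qquad C^{-1}L^\alpha\le\kappa:=\|V\|\le L,\tag{7}$$
where the lower estimate is obtained on a constant vector.

**3.2. Lemma.** *For every $t<L$ there is a non-negative matrix $(A_{lk})_{l\le t<k\le L}$, of $\ell_2$-operator norm at most $C$, such that*
$$a_{j-l}=\sum_{k>t}A_{lk}\,a_{j-k}\qquad(l\le t<j\le L).$$

*Proof.* Put $p=t+1-l$ and $h(z)=\sum_{k\ge p}a_kz^k$. From $(k+1)a_{k+1}=(k+\alpha)a_k$ we get
$$\big((1-z)^\alpha h(z)\big)'=pa_pz^{p-1}(1-z)^{\alpha-1}.$$
Write $(1-z)^{\alpha-1}=\sum b_rz^r$, so that $0<b_r\le C(r+1)^{-\alpha}$. Integration gives
$$h(z)=(1-z)^{-\alpha}\sum_{r\ge0}\frac{pa_pb_r}{p+r}\,z^{p+r}.$$
Comparing coefficients, we obtain the required identity with
$$A_{l,\,t+1+r}=\frac{pa_pb_r}{p+r}\le C\,\frac{p^\alpha(r+1)^{-\alpha}}{p+r}.$$
Since $\alpha<1/2$, Schur's test with the weights $p^{-1/2}$ and $(r+1)^{-1/2}$ bounds the norm. $\blacksquare$

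Put
$$N_l=2^{L^{3l}},\qquad H_l=\ell_2^{N_{l+1}},\qquad H=H_1\oplus\dots\oplus H_L .$$
For $x\in H$, let $x_l$ be its component in $H_l$. Let $Q_t$ be the coordinate projection onto $H_t\oplus\dots\oplus H_L$, and put $Q_{L+1}=0$. We call a norm on $H$ *admissible* if the following hold with a constant $C$ independent of $L$:

(a) on each $H_l$, the norm is $C$-equivalent to $|\cdot|$;

(b) $\|Q_t\|\le C$ for all $t$;

(c) $Q_tH$ has the property $H(N_{t+1},C)$ for all $t\le L$.

The Euclidean norm is admissible. For any admissible norm, (a) and (b) give $|x_l|\le C\|x\|$.

**3.3. Lemma.** *An admissible norm satisfies condition 3) of Theorem 2.4 with $K\le C$, and one can take $P=0$ for $n\le N_2$. The dual of an admissible norm is admissible.*

*Proof.* For $n\le N_2$, use (c) with $t=1$. For $N_t<n\le N_{t+1}$ with $2\le t\le L$, take $P=1-Q_t$, which has rank at most $2N_t$. For $n>N_{L+1}$, take $P=1$.

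By Theorem 2.4 and (W4), the $K$-convexity constant of the norm is at most $C$. Conditions (a) and (b) pass to the dual norm directly. By (b), the space $Q_tH$ with the dual norm is $C$-isomorphic to the dual of $Q_tH$ with the given norm. Thus (c) follows from the duality between type and cotype in $K$-convex spaces, which preserves the number of vectors. $\blacksquare$

Next we fix two large, almost orthogonal systems. Put $M=N_{L+1}^3$ and take disjoint index sets $\Omega_1,\Omega_2$ of size $M$. There are vectors $z_i\in H$, $i\in\Omega_1\cup\Omega_2$, with all coordinates $\pm1$, such that
$$\tfrac12\,\mathrm{id}\le\frac1M\sum_{i\in\Omega}z_i\otimes z_i\le\tfrac32\,\mathrm{id}\qquad(\Omega=\Omega_1,\Omega_2),\tag{8}$$
and such that the unit vectors $\theta_{ij}=N_{j+1}^{-1/2}(z_i)_j\in H_j$ satisfy
$$|\langle\theta_{ij},\theta_{i'j}\rangle|\le N_{j+1}^{-1/4}\qquad(i\ne i',\ j\le L).\tag{9}$$
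To see this, choose all the signs at random. The expected squared Hilbert–Schmidt distance from the average in (8) to the identity is at most $(\dim H)^2/M\le4/N_{L+1}$. By Hoeffding's inequality, (9) fails with probability at most $8LM^2\exp(-\sqrt{N_2}/2)$. Both quantities tend to zero as $L\to\infty$, because $\log_2M=3L^{3L+3}$ and $N_2=2^{L^6}$.

Let $\Omega$ be one of the two index sets. Define $m_l$, $q_l$ and a norm $\|\cdot\|_{(l)}$ on $\mathbb R^\Omega$ by
$$m_l=N_l^{L^2},\qquad\frac12-\frac1{q_l}=L^{-3l},\qquad\|y\|_{(l)}=\max_{|I|\le m_l}\|y_I\|_{q_l},$$
where $y_I$ is the restriction of $y$ to $I\subset\Omega$. These norms increase with $l$. We have $2<q_l\le3$ and
$$N_l^{1/2-1/q_l}=2,\qquad m_l^{1/q_l-1/2}=2^{-L^2}.\tag{10}$$
For $x\in H$ put
$$U_jx=(\langle x_j,\theta_{ij}\rangle)_{i\in\Omega},\qquad Y_lx=\sum_{j\ge l}a_{j-l}U_jx,\qquad p_l(x)=\|Y_lx\|_{(l)} .$$

If $l\le j$, then by (9) the Gram matrix of any $N_lm_l$ of the vectors $\theta_{ij}$ has norm at most 2. Consequently,
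$$|(U_jx)_I|\le\sqrt2\,|x_j|\qquad(l\le j,\ |I|\le N_lm_l).\tag{11}$$

**3.4. Lemma.** *If $\|\cdot\|$ is admissible, then so is the norm*
$$\|x\|_\Omega=\Big(\|x\|^2+\sum_{l\le L}p_l(x)^2\Big)^{1/2}.$$

*Proof.* For $x\in H_t$, (7) and (11) give $\sum_lp_l(x)^2\le C|x|^2$. This proves (a).

For $x\in Q_{t+1}H$ and $l\le t$, Lemma 3.2 gives $Y_lx=\sum_{k>t}A_{lk}Y_kx$. As the norms $\|\cdot\|_{(l)}$ increase, we have $p_l(x)\le\sum_{k>t}A_{lk}p_k(x)$. Hence
$$\sum_{l\le t}p_l(x)^2\le C\sum_{l>t}p_l(x)^2\qquad(x\in Q_{t+1}H).$$
For $l>t$ and any $x$, we have $p_l(Q_{t+1}x)=p_l(x)$. So (b) follows. Writing $x=x_t+Q_{t+1}x$, we also obtain
$$\|x\|_\Omega^2\asymp\|x\|^2+\sum_{l>t}p_l(x)^2\qquad(x\in Q_tH).\tag{12}$$

To prove (c), take at most $N_{t+1}$ vectors $x^\nu\in Q_tH$ and put $r=(\sum\|x^\nu\|^2)^{1/2}$. Fix $l>t$, and set
$$S_l=\Big(\sum_\nu p_l(x^\nu)^2\Big)^{1/2},\qquad R_l=\Big(\mathbb E\,p_l\big(\textstyle\sum_\nu\varepsilon_\nu x^\nu\big)^2\Big)^{1/2}.$$
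We claim that
$$R_l\le CS_l+r/L,\qquad S_l\le CR_l+r/L.\tag{13}$$

Write $m=m_l$, $q=q_l$, $y^\nu=Y_lx^\nu$ and $y=\sum\varepsilon_\nu y^\nu$. Define the square function $s\in\mathbb R^\Omega$ by $s(i)^2=\sum_\nu y^\nu(i)^2$. By (11), $|s_J|\le CLr$ whenever $|J|\le N_lm$. Let $I$ be a set of $m$ coordinates on which $s$ is largest. Then
$$s(i)\le CLr\,m^{-1/2}\qquad(i\notin I).\tag{14}$$
The Khintchine and Minkowski inequalities give
$$(\mathbb E\|y_I\|_q^2)^{1/2}\asymp\|s_I\|_q\le S_l .$$

We have $\|y\|_{(l)}\le\|y_I\|_q+m^{1/q}\max_{i\notin I}|y(i)|$. The subgaussian estimate for a maximum of $M$ Rademacher sums, together with (14) and (10), yields
$$R_l\le CS_l+CL\sqrt{\log M}\;2^{-L^2}r .$$
Since $\log M=2^{O(L\log L)}$, this proves the first inequality in (13).

For the second, let $J$ be the union of sets on which the maxima defining the $\|y^\nu\|_{(l)}$ are attained. There are at most $N_l$ vectors, so $|J|\le N_lm$. By Hölder's inequality and (10),
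$$S_l\le2\Big(\sum_\nu\|y^\nu_J\|_q^q\Big)^{1/q}\le2\|s_J\|_q\le2\|s_I\|_q+2\|s_{J\setminus I}\|_\infty^{1-2/q}\,|s_J|^{2/q}.$$
The first term on the right is at most $CR_l$. By (14) and (10), the second is at most $CL2^{-L^2}r$. This proves (13).

Square the inequalities (13) and sum over $l>t$. The error terms add up to at most $2r^2/L$. Combined with (12) and with property (c) of $\|\cdot\|$, this gives (c) for $\|\cdot\|_\Omega$. $\blacksquare$

*Proof of Theorem 3.1.* Apply Lemma 3.4 to the Euclidean norm, with $\Omega=\Omega_1$, and call the result $\|\cdot\|'$. Let $\|\cdot\|''$ be its dual norm. Apply Lemma 3.4 to $\|\cdot\|''$, with $\Omega=\Omega_2$, and call the resulting space $X_L$. By Lemmas 3.3 and 3.4, its norm is admissible.

We estimate $d(X_L)$ from below. Choose a unit vector $c\in\mathbb R^L$ with $V^*Vc=\kappa^2c$, and put $v_i=\sum_jc_j\theta_{ij}$. For $i\in\Omega_2$, the $i$-th coordinate of $Y_lv_i$ is $(Vc)_l$. Therefore
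$$\|v_i\|_{X_L}\ge|Vc|=\kappa\qquad(i\in\Omega_2).\tag{15}$$

Now let $i\in\Omega_1$. For $x\in H$ put $b=(\langle x_j,\theta_{ij}\rangle)_{j\le L}$. Looking again at the $i$-th coordinates, we get $\|x\|'\ge|Vb|$. Hence
$$|\langle v_i,x\rangle|=|\langle c,b\rangle|=\kappa^{-2}|\langle Vc,Vb\rangle|\le\kappa^{-1}\|x\|' ,$$
that is, $\|v_i\|''\le1/\kappa$. By (9), the seminorms built from $\Omega_2$ satisfy
$$p_l(v_i)\le L\,m_l^{1/2}N_{l+1}^{-1/4}\le L^{-2}.$$
Since $\kappa\le L$, it follows that
$$\|v_i\|_{X_L}\le2/\kappa\qquad(i\in\Omega_1).\tag{16}$$

All the $v_i$ are images of the $z_i$ under one diagonal operator. So (8) shows that, for every Euclidean norm on $H$, the mean square of the norms of the $v_i$ over $\Omega_2$ is at most 3 times the mean square over $\Omega_1$. With (15), (16) and (7), this gives
$$d(X_L)\ge\kappa^2/4\ge C^{-1}L^{2\alpha}.$$
On the other hand, $\log\log\dim X_L\le CL\log L$. Thus $d(X_L)\ge(\log\log\dim X_L)^\beta$ for all large $L$.

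Finally, write $N_2(L)=2^{L^6}$. Choose large integers $L_1<L_2<\dots$ with $N_2(L_{k+1})\ge2\dim X_{L_k}$, and put
$$X=\Big(\sum_kX_{L_k}\Big)_{\ell_2}.$$
This space satisfies the required lower estimate. To show that it is weak Hilbert, we check condition 3) of Theorem 2.4.

If $n\le N_2(L_1)$, take $P=0$. Otherwise, let $k$ be the last index with $N_2(L_k)<n$. The summands before the $k$-th have total dimension less than $n$. Let $P$ be the identity on them, the projection of Lemma 3.3 on the $k$-th summand, and zero on the later ones. Then $\|P\|\le C$ and $\operatorname{rank}P\le Cn$. In both cases, $\ker P$ is an $\ell_2$-sum of spaces with the property $H(n,C)$, and so has this property itself. $\blacksquare$

The theorem of Nielsen and Tomczak-Jaegermann quoted in § 0 now gives the following.

**3.5. Corollary.** *There is a separable weak Hilbert space which is not isomorphic to a subspace of any weak Hilbert space with an unconditional basis.* $\blacksquare$

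In particular, Theorem 2.2 cannot be reduced to the unconditional case by an embedding.

**3.6. Remark.** The lower estimate in Theorem 3.1 is proved along a sparse sequence of dimensions. I do not know whether one space can satisfy it for all large $n$.
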